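\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\w}{\omega}
\newcommand{\cont}{\mathfrak c}
\newcommand{\Q}{\mathbb Q}
\newcommand{\rest}{{\restriction}}
\newcommand{\cat}{{}^\frown}
\newcommand{\seq}[1]{\langle #1\rangle}

\title{Cohen reals and the countable chain condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We apply the test that defines nowhere dense ultrafilters to families of
sets attached to forcing notions. It is consistent with ZFC that every ccc
forcing which adds an unbounded real adds a Cohen real. Relative to a
supercompact cardinal, it is consistent that every complete ccc Boolean
algebra is the product of a Maharam algebra and an algebra which adds a
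Cohen real. This settles Prikry's basis problem for ccc forcing, in the
form left open by Talagrand's example.
\end{abstract}

\maketitle

\section{Saturated families}

Call a family $J$ of subsets of $\w$ \emph{saturated} if every sequence
$\seq{Z_z:z\in2^\w}$ of subsets of $\w$ with pairwise finite intersections
has a term in $J$. A \emph{Cohen map} for $J$ is a function
$\varphi:\w\to2^{<\w}$ such that for every sequence $\seq{D_l:l<\w}$ of
dense open subsets of $2^{<\w}$ there is $Z\in J$ satisfying
\begin{equation}\label{good}
\text{for each $l$, $\varphi(k)\in D_l$ for all but finitely many
$k\in\w\setminus Z$.}
\end{equation}
As usual, $D\subseteq2^{<\w}$ is open if it is closed under extensions, and
dense if every string has an extension in $D$. We write $[s]$ for the set
of points of $2^\w$ extending $s$.

The definition is modelled on Baumgartner's $I$-ultrafilters \cite{Bau},
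in which an ultrafilter is tested by mapping $\w$ into a space with a notion
of smallness. In particular, $u$ is \emph{nowhere dense} if every
$F:\w\to2^\w$ sends some member of $u$ to a nowhere dense set. The ideal
dual to a nonprincipal ultrafilter $u$ is saturated. If it has a Cohen map
$\varphi$, then $F(k)=\varphi(k)\cat00\ldots$ shows that $u$ is not nowhere
dense. We shall apply the same test to a family which need not be an ideal,
and whose saturation comes from a chain condition.

Prikry asked whether it is consistent that every nontrivial ccc forcing adds
a Cohen real or a random real; see \cite{Vel} and \cite[\S4]{Sh666}. After
Talagrand's example \cite{Tal}, the measure algebras in this question have
to be replaced by the \emph{Maharam algebras}, the complete Boolean algebras
that carry a strictly positive continuous submeasure (see \cite{FV2}).

The problem then falls into two halves, according to whether the forcing
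adds an \emph{unbounded real}, that is, an element of $\w^\w$ not dominated
by any function in the ground model. Balcar, Jech and Paz\'ak \cite{BJP} and
Veli\v ckovi\'c \cite{Vel} dealt with the forcings that do not: under the
P-ideal dichotomy these are Maharam algebras. The other half asks whether,
consistently, every ccc forcing that adds an unbounded real adds a Cohen
real. Shelah \cite{Sh480} proved this in ZFC for Suslin ccc forcings.
B\l aszczyk and Shelah \cite{BS} proved that every atomless
$\sigma$-centered forcing adds a Cohen real if and only if there is no
nonprincipal nowhere dense ultrafilter, and the latter is consistent by
\cite{Sh594}. For arbitrary ccc forcings Shelah \cite{Sh723} obtained the
weaker conclusion that, consistently, no nontrivial one has the Laver
property. We remove the restrictions, and then put the two halves together.

\begin{theorem}\label{main}
If ZFC is consistent, then so is ZFC together with the following statement:
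every forcing which has no antichain of size $\cont$ and adds an unbounded
real adds a Cohen real. In particular, this is then true of every ccc
forcing.
\end{theorem}

\begin{theorem}\label{basis}
If ZFC with a supercompact cardinal is consistent, then so is ZFC together
with the following statement: every complete ccc Boolean algebra has the
form $B_0\times B_1$, where $B_0$ is a Maharam algebra and $B_1$ adds a
Cohen real. (Either factor may be absent.)
\end{theorem}

Here and below, a forcing \emph{adds} a real of some kind if every condition
forces that there is one. The chain condition in Theorem~\ref{main} cannot
be weakened, since Laver forcing has size $\cont$ and adds no Cohen real.

The link with saturated families is a theorem of ZFC. The device of
concatenating strings along an unbounded real is familiar from
\cite{Sh480,BS}.

\begin{proposition}\label{link}
Suppose every saturated family has a Cohen map. Then every forcing which has
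no antichain of size $\cont$ and adds an unbounded real adds a Cohen real.
\end{proposition}

\begin{proof}
Let $\dot x$ be forced to be unbounded over $V$. In the extension, say that
a set $Z\subseteq\w$ from $V$ \emph{traps} $x$ if there is
$h:\w^{<\w}\to\w$ in $V$ such that
\[
\forall n\quad x(n)\in Z\ \text{ or }\ x(n)\le h(x\rest n).
\]
Two sets with finite intersection cannot both trap $x$. Indeed, if
$Z\cap Z'\subseteq m$ and $h,h'$ are the witnesses, then
$x(n)\le\max\{m,h(x\rest n),h'(x\rest n)\}$ for all $n$. So $x$ is a branch
of a finitely branching tree from $V$, and is bounded.

Working in $V$, let
\[
J=\{Z\subseteq\w:\ \Vdash\text{``$Z$ does not trap $\dot x$''}\}.
\]
Suppose the sets $Z_z$, $z\in2^\w$, have pairwise finite intersections and
none is in $J$. Choose conditions $p_z$ forcing that $Z_z$ traps $\dot x$.
By the last paragraph they form an antichain of size $\cont$, which is
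impossible. Thus $J$ is saturated, and it has a Cohen map $\varphi$.

For $t\in\w^n$ put
$c_t=\varphi(t(0))\cat\cdots\cat\varphi(t(n-1))$. We claim that
$c=\bigcup_nc_{x\rest n}$ is a Cohen real. Let $D\in V$ be dense open. The
sets
\[
D_t=\{s\in2^{<\w}:c_t\cat s\in D\},\qquad t\in\w^{<\w},
\]
are dense open, and there are countably many. So in $V$ there are $Z\in J$
and $h:\w^{<\w}\to\w$ such that $\varphi(k)\in D_t$ whenever $k\notin Z$ and
$k>h(t)$. Since $Z$ does not trap $x$, there is $n$ with $x(n)\notin Z$ and
$x(n)>h(x\rest n)$. Then $c_{x\rest(n+1)}\in D$.
\end{proof}

\section{Forcing with a group}

For each pair $s,t\in2^{<\w}$ choose a homeomorphism of $2^\w$ which maps
$2^\w\setminus[t]$ into $[s]$. This is possible because any nonempty proper
clopen subset of $2^\w$ can be carried onto any other. Let $G$ be the
countable group generated by these homeomorphisms. Write $G$ as the union of
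finite sets
\[
\{1\}=G_0\subsetneq G_1\subsetneq G_2\subsetneq\cdots.
\]
The group acts on functions with values in $G$ by $(gw)(k)=g\circ w(k)$. For
$H\subseteq G$ we write $Hw=\{hw:h\in H\}$.

Let $m<\w$. An \emph{$m$-condition} is a set of functions from $[m,\infty)$
to $G$ of the form
\[
\prod_{n<\w}H_nw_n=\{f:\forall n\ f\rest I_n\in H_nw_n\},
\]
where
\begin{enumerate}
\item[(i)] $I_0<I_1<\cdots$ partition $[m,\infty)$ into nonempty finite
intervals, called \emph{blocks}, and $w_n:I_n\to G$;
\item[(ii)] each $H_n$ is a nonempty finite subset of $G$;
\item[(iii)] each $g\in G$ belongs to $H_n$ for all but finitely many $n$.
\end{enumerate}
Let $\Q$ be the set of $0$-conditions, ordered by inclusion. Conditions are
compact subsets of $G^\w$, with $G$ discrete. By replacing finitely many
$H_n$ with singletons we can decide any initial segment, so a generic filter
determines a unique $f\in G^\w$ lying in all its members. For $f\in G^\w$
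put
\[
\varphi_f(k)=\bigl(f(k)(\bar0)\bigr)\rest k\in2^{<\w},
\]
where $\bar0\in2^\w$ is the zero sequence.

The idea of keeping a symmetry free on each block comes from Shelah's forcing
against nowhere dense ultrafilters \cite{Sh594}. It is also behind the parity
arguments for Silver forcing in \cite{CG,CGV}. Saturated filters are used
with a variant of Shelah's forcing in \cite{CZ}. The point of $\Q$ is that it
depends on no filter and keeps some freedom at all but finitely many
coordinates. Both features are needed for an arbitrary saturated family.

We use two simple observations. First, if $T$ is an $m$-condition and
$g\in G$, then $gT=\{gf:f\in T\}$ is an $m$-condition. Second, if
$\sigma\in G^m$, then the conditions in $\Q$ all of whose members extend
$\sigma$ are exactly the sets $\sigma\cat T$ with $T$ an $m$-condition. For
in such a condition $H_n$ is a singleton whenever $I_n$ meets $[0,m)$, so the
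blocks may be cut at $m$.

\begin{lemma}\label{fusion}
Let $P\in\Q$ and let $E_j\subseteq\Q$ be dense open for $j<\w$. There are
$Q\subseteq P$ in $\Q$ and sets $F_j\subseteq E_j$, each predense below $Q$,
such that $|F_j|\le|G_0|\cdots|G_j|$. If $P$ and each $E_j$ belong to a
countable $M\prec H(\theta)$ containing the definition of $\Q$, we may take
$F_j\subseteq M$.
\end{lemma}

\begin{proof}
We construct integers $m_j$, finite sets $S_j\subseteq G^{m_j}$, and
$m_j$-conditions $T_j$. The induction hypothesis is that $T_j$ is written as
$\prod_nH_nw_n$ with $G_j\subseteq H_n$ for \emph{all} $n$. Start with
$m_0=0$, $S_0=\{\emptyset\}$ and $T_0=P$. The hypothesis holds after we
replace finitely many pairs $(H_n,w_n)$ by $(H_nh^{-1},hw_n)$ with
$h\in H_n$.

Given $T_j=\prod_nH_nw_n$, let $H'_n=\{h:G_jh\subseteq H_n\}$. These sets are
finite, contain $1$, and satisfy (iii). So $U=\prod_nH'_nw_n$ is an
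$m_j$-condition, and $gU\subseteq T_j$ for all $g\in G_j$.

Consider the pairs $(\sigma,g)\in S_j\times G_j$ one at a time. The condition
$\sigma\cat gU$ has an extension in $E_j$, necessarily of the form
$\sigma\cat U'$. Replace $U$ by its subset $g^{-1}U'$ and go on to the next
pair. Since $E_j$ is open, we end with an $m_j$-condition $U=\prod_nK_nu_n$
such that
\begin{equation}\label{step}
gU\subseteq T_j\quad\text{and}\quad\sigma\cat gU\in E_j
\qquad\text{for all }(\sigma,g)\in S_j\times G_j.
\end{equation}

By (iii) there is $r\ge1$ such that $G_{j+1}\subseteq gK_n$ for all
$g\in G_j$ and $n\ge r$. Let $m_{j+1}$ be the least element of the domain of
$u_r$. Let $v_j$ be the restriction to $[m_j,m_{j+1})$ of some member of $U$.
Put
\[
S_{j+1}=\{\sigma\cat gv_j:\sigma\in S_j,\ g\in G_j\},\qquad
T_{j+1}=\prod_{n\ge r}\Bigl(\bigcap_{g\in G_j}gK_n\Bigr)u_n.
\]
Then $T_{j+1}$ is an $m_{j+1}$-condition satisfying the induction hypothesis.
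Moreover $(gv_j)\cat T_{j+1}\subseteq gU$ for each $g\in G_j$. Hence
\eqref{step} has two consequences: the set
\[
F_j=\{\tau\cat T_{j+1}:\tau\in S_{j+1}\}
\]
is contained in $E_j$, and the compact sets
$X_j=\bigcup_{\sigma\in S_j}\sigma\cat T_j$ decrease. Clearly
$|F_j|\le|G_0|\cdots|G_j|$.

Let $Q=\prod_jG_jv_j$, which belongs to $\Q$. If $f\in Q$ and $i\ge j$, then
$f\rest m_i\in S_i$, so $f\rest m_i$ extends to a member of
$X_i\subseteq X_j$. As $X_j$ is closed, $f\in X_j$. Thus $Q\subseteq X_j$ for
all $j$, and in particular $Q\subseteq P$.

Any extension of $Q$ has a further extension whose members all have the same
restriction $\tau$ to $m_{j+1}$. Being a subset of $X_{j+1}$, this further
extension is contained in $\tau\cat T_{j+1}\in F_j$. So $F_j$ is predense
below $Q$. Finally, each step of the construction involves only finitely many
choices, and these can be made in $M$.
\end{proof}

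Recall that a forcing has the \emph{Sacks property} if for every
$y\in\w^\w$ in the extension there is a function $S$ in the ground model with
$y(n)\in S(n)$ and $|S(n)|\le n+1$ for all $n$.

\begin{corollary}\label{sacks}
$\Q$ is proper and has the Sacks property.
\end{corollary}

\begin{proof}
If the $E_j$ enumerate the dense open sets in $M$, then $Q$ is $M$-generic.
For the Sacks property let $b_j=|G_0|\cdots|G_j|$, and let $E_j$ consist of
the conditions deciding $\dot y\rest b_{j+1}$. Given $n$, take the largest
$j$ with $b_j\le n+1$. Then $n<b_{j+1}$, so $Q$ leaves at most $b_j\le n+1$
possible values for $\dot y(n)$.
\end{proof}

Up to this point any countably infinite group would have served. The next
lemma uses the action on $2^\w$.

\begin{lemma}\label{perfect}
Let $P\in\Q$ and let $D_l\subseteq2^{<\w}$ be dense open for $l<\w$. There
are conditions $P_z\subseteq P$ and sets $Z_z\subseteq\w$, for $z\in2^\w$,
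such that
\begin{enumerate}
\item[(a)] $Z_z\cap Z_{z'}$ is finite whenever $z\ne z'$;
\item[(b)] for every $f\in P_z$, \eqref{good} holds with $\varphi=\varphi_f$
and $Z=Z_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $P=\prod_nH_nw_n$, with blocks $I_n$. Fix $j$. For any string $s$ and
any $g\in G$, the image of $[s]$ under $g$ is open and nonempty, so it
contains $[d]$ for some $d\in D_0\cap\cdots\cap D_j$. Hence $s$ has an
extension $s'$ such that $g$ maps $[s']$ into $[d]$. Treating the members of
$G_j$ in turn, we obtain a string $s_j$ and an integer $e_j$ such that
\begin{equation}\label{small}
\begin{gathered}
\text{each $g\in G_j$ maps $[s_j]$ into $[d]$}\\
\text{for some $d\in D_0\cap\cdots\cap D_j$ of length at most $e_j$.}
\end{gathered}
\end{equation}
For each string $t$ of length $j$ choose $a_t\in G$ which maps
$2^\w\setminus[t]$ into $[s_j]$.

Say that $j$ is \emph{available at} $n$ if $j\le n$, $e_j\le\min I_n$, and
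$G_ja_t\subseteq H_n$ for all $t$ of length $j$. By (iii), each $j$ is
available at all but finitely many $n$. So there is $n_0$ such that for
$n\ge n_0$ there is a largest $j(n)$ available at $n$, and $j(n)\to\infty$.
Define
\[
P_z=\prod_{n<n_0}H_nw_n\times
\prod_{n\ge n_0}G_{j(n)}\bigl(a_{z\rest j(n)}w_n\bigr),
\]
\[
Z_z=\bigcup_{n\ge n_0}\{k\in I_n:w_n(k)(\bar0)\in[z\rest j(n)]\}.
\]
Since $j(n)\to\infty$, $P_z$ is a condition. It is contained in $P$ by
availability. If $z\ne z'$, then $[z\rest j(n)]$ and $[z'\rest j(n)]$ are
disjoint for all large $n$, and this gives (a).

For (b), let $f\in P_z$, $n\ge n_0$ and $k\in I_n\setminus Z_z$, and write
$j=j(n)$. There is $g\in G_j$ with $f(k)=g\circ a_{z\rest j}\circ w_n(k)$.
The point $w_n(k)(\bar0)$ lies outside $[z\rest j]$, so $a_{z\rest j}$ sends
it into $[s_j]$. By \eqref{small}, $f(k)(\bar0)$ extends a string
$d\in D_0\cap\cdots\cap D_j$ of length at most $e_j\le k$. So $\varphi_f(k)$
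extends $d$, and therefore lies in $D_l$ for all $l\le j(n)$. As
$j(n)\to\infty$, (b) follows.
\end{proof}

\section{Unbounded reals}

Consider the following two statements.
\begin{enumerate}
\item[(A)] There is a family $\mathcal D$ of at most $\aleph_1$ dense open
subsets of $2^{<\w}$ such that every dense open subset of $2^{<\w}$ contains
a member of $\mathcal D$.
\item[(B)] For any $\aleph_1$ dense subsets of $\Q$ there is $f\in G^\w$
which lies in some member of each of them.
\end{enumerate}

\begin{theorem}\label{axioms}
If \textup{(A)} and \textup{(B)} hold, then every saturated family has a
Cohen map.
\end{theorem}

\begin{proof}
Let $J$ be saturated. For $D\in\mathcal D$ the sets
$D_l=\{s:0^l1\cat s\in D\}$, $l<\w$, are dense open. Let $E_D$ be the set of
$P\in\Q$ for which there is $Z\in J$ such that, for all $f\in P$,
\eqref{good} holds for $\varphi_f$, $Z$ and $\seq{D_l:l<\w}$. This set is
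dense: in Lemma~\ref{perfect} some $Z_z$ belongs to $J$, and then
$P_z\in E_D$. By (B), choose $f$ lying in a member of every $E_D$.

Now let $\seq{D'_l:l<\w}$ be any sequence of dense open sets. The set
$\{0^l1\cat s:l<\w,\ s\in D'_l\}$ is dense open, so it contains some
$D\in\mathcal D$. Then $D_l\subseteq D'_l$ for all $l$. So the set $Z\in J$
which works for $\varphi_f$ and $\seq{D_l:l<\w}$ also works for
$\seq{D'_l:l<\w}$. Thus $\varphi_f$ is a Cohen map for $J$.
\end{proof}

We obtain (A) from a well-known consequence of the Sacks property (see
\cite{BJ}), whose short proof we include.

\begin{lemma}\label{cover}
After forcing with the Sacks property, every dense open $D\subseteq2^{<\w}$
contains a dense open set from the ground model.
\end{lemma}

\begin{proof}
For each $l$ there is a string $w$ such that $\sigma\cat w\in D$ for all
$\sigma$ of length $l$, and any extension of $w$ has the same property. The
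extension has no unbounded reals. So there is an increasing sequence
$\seq{l_i:i<\w}$ in $V$ such that for each $i$ such a string $w_i$ exists for
$l=l_i$ with length $l_{i+1}-l_i$.

Partition $\w$ into consecutive intervals $L_n$ with $|L_n|=n+1$. By the
Sacks property there is in $V$ a list, for each $n$, of $n+1$ candidates for
$\seq{w_i:i\in L_n}$, one of which is correct. We may assume that all
candidates consist of strings of the right lengths. Index the candidates by
$L_n$, and for $i\in L_n$ let $v_i$ be the $i$th entry of the candidate with
index $i$. Then $\seq{v_i:i<\w}\in V$, and each $L_n$ contains an $i$ with
$v_i=w_i$.

Take the set of strings which, for some $n$, carry $v_i$ on $[l_i,l_{i+1})$
for every $i\in L_n$. It is dense open, lies in $V$, and is contained in $D$.
\end{proof}

We use the following standard facts about countable support iterations of
proper forcings \cite{PIF,BJ}. Such iterations are proper, and they have the
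Sacks property if every iterand does. If CH holds, the length is $\w_2$, and
the iterands have size at most $\cont$, then the iteration is $\aleph_2$-cc
and CH holds in the intermediate models $V_\alpha$. In that case every real
appears in some $V_\alpha$ with $\alpha<\w_2$, and no new reals appear at
stages of cofinality $\w_1$.

\begin{proof}[Proof of Theorem~\ref{main}]
Assume CH, and iterate $\Q$ with countable support for $\w_2$ steps. By
Corollary~\ref{sacks} and Lemma~\ref{cover}, the dense open sets of the
ground model witness (A) in the final model.

For (B), let $E_\xi$, $\xi<\w_1$, be dense subsets of $\Q$ in the final
model. We identify conditions with real codes, noting that inclusion between
coded conditions is absolute. There is $\alpha<\w_2$ of cofinality $\w_1$
such that
\begin{enumerate}
\item[(1)] for each $\xi$, every condition in $V_\alpha$ has an extension in
$E_\xi\cap V_\alpha$;
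\item[(2)] $\seq{E_\xi\cap V_\alpha:\xi<\w_1}\in V_\alpha$.
\end{enumerate}
This is the usual closure argument. For each $\beta<\w_2$, the reals of
$V_\beta$ are given by $\aleph_1$ names. For each such name $\dot P$ and each
$\xi$, choose a maximal antichain deciding whether $\dot P\in\dot E_\xi$, and
a name for an extension of $\dot P$ in $\dot E_\xi$ (if $\dot P$ is a
condition). By the chain condition, all these objects belong to some stage
$\beta'<\w_2$. Any $\alpha$ of cofinality $\w_1$ closed under
$\beta\mapsto\beta'$ satisfies (1) and (2).

The function $f$ added at stage $\alpha$ is $\Q$-generic over $V_\alpha$, so
it lies in a member of each $E_\xi\cap V_\alpha$. Thus (B) holds.
Theorem~\ref{axioms} and Proposition~\ref{link} complete the proof.
\end{proof}

\emph{Remark.} The statement in Theorem~\ref{main} is independent of ZFC.
To see this, note that an atomless $\sigma$-centered complete Boolean algebra
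adds an unbounded real. Cover its nonzero elements by ultrafilters $U_n$, and
choose a maximal antichain disjoint from each $U_n$. A member of $U_n$ must
meet infinitely many elements of the $n$th antichain, so no condition bounds
the real determined by these antichains. By \cite{BS}, the statement
therefore fails whenever there is a nonprincipal nowhere dense ultrafilter.
Since $P$-points are nowhere dense \cite{Bau}, it fails under CH. The same
argument shows that Theorem~\ref{main} contains the $\sigma$-centered case.

\section{Maharam algebras}

An ideal $\mathcal I$ of countable subsets of a set $S$, containing the finite
sets, is a \emph{P-ideal} if every countable subfamily of $\mathcal I$ has an
upper bound in $\mathcal I$ modulo finite sets. The \emph{P-ideal dichotomy}
(PID) says that for each such $\mathcal I$, either some uncountable subset of
$S$ has all its countable subsets in $\mathcal I$, or $S$ is a countable
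union of sets with no infinite subset in $\mathcal I$. We need two published
results.

\begin{enumerate}
\item[(I)] (Todorcevic \cite{Tod}.) If the second alternative fails for
$\mathcal I$, then some proper forcing which adds no reals adds an uncountable
subset of $S$, every countable subset of which is contained in a member of
$\mathcal I$.
\item[(II)] (Balcar, Jech and Paz\'ak \cite{BJP}; Veli\v ckovi\'c
\cite{Vel}.) Under PID, every weakly distributive complete ccc Boolean
algebra is a Maharam algebra.
\end{enumerate}
For complete ccc algebras, weak distributivity means that no condition forces
the existence of an unbounded real.

\begin{proof}[Proof of Theorem~\ref{basis}]
Let $\kappa$ be supercompact. After a small forcing we may assume CH. Let
$\ell$ be a Laver function for $\kappa$. Form the countable support iteration
of length $\kappa$ which uses $\ell(\alpha)$ at stage $\alpha$ if it names a
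proper forcing with the Sacks property, and the trivial forcing otherwise.
The iteration is proper and has the Sacks property. So Lemma~\ref{cover}
gives (A) in the extension.

Baumgartner's consistency proof for the Proper Forcing Axiom (see
\cite[Chapter 31]{Jech}) applies to this iteration. The only addition is that
the Sacks property of a given forcing, like its properness, is seen by the
target model of a sufficiently closed embedding. The proof shows that in the
extension, for every proper forcing with the Sacks property and any
$\aleph_1$ dense subsets of it, some filter meets them all.

By Corollary~\ref{sacks} this applies to $\Q$. The members of a filter in
$\Q$ have a common point by compactness, so (B) holds.

It also applies to the forcing in (I). Take a name for an injection of $\w_1$
into the new set. For each $\alpha<\w_1$, meet the dense set of conditions
which decide the $\alpha$th value and also decide a member of $\mathcal I$
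containing all earlier values. The decided values form an uncountable set
whose countable subsets lie in $\mathcal I$. So PID holds.

Now let $B$ be a complete ccc Boolean algebra in this model. Let $b$ be the
Boolean value of ``there is an unbounded real''. The restriction of $B$ to
the complement of $b$ is weakly distributive, hence Maharam by (II). The
restriction to $b$ adds a Cohen real by Theorem~\ref{axioms} and
Proposition~\ref{link}. And $B$ is the product of these two restrictions.
\end{proof}

\begin{corollary}
Relative to a supercompact cardinal, it is consistent that the product of any
two atomless ccc forcings adds a Cohen real.
\end{corollary}

\begin{proof}
Work in the model of Theorem~\ref{basis}. For densely many pairs of
conditions, either one factor adds a Cohen real below its condition, or both
factors are atomless Maharam algebras below theirs. Farah and
Veli\v ckovi\'c \cite{FV2} proved that the product of two atomless Maharam
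algebras adds a Cohen real.
\end{proof}

\emph{Remark.} Some large cardinal hypothesis is needed for
Theorem~\ref{basis}. Its conclusion implies that every weakly distributive
complete ccc algebra is Maharam, and by \cite{FV1} this already has large
cardinal strength.

We do not know whether the conclusion of Theorem~\ref{basis} is consistent
with $\cont>\aleph_2$. Nor do we know whether the theorem of B\l aszczyk and
Shelah extends to all ccc forcings: if there is no nonprincipal nowhere dense
ultrafilter, must every ccc forcing that adds an unbounded real add a Cohen
real?

\end{document}
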